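\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{myclaim}{Claim}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Pro}{\mathcal P}
\newcommand{\C}{\mathcal C}
\newcommand{\MP}{\widehat{\mathcal M}_P}
\newcommand{\CSP}{\#\mathrm{CSP}}
\newcommand{\torso}[2]{#1\langle #2\rangle}

\title{\bf One Family of Minors Marks Precisely the Reach of Holographic Algorithms for Boolean \#CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matchgates make certain \#P-hard Boolean counting CSPs tractable on planar graphs, and it is known exactly which ones. We determine how far beyond the plane this tractability extends.

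Let $\F$ be any finite set of complex-valued Boolean constraint functions, not necessarily symmetric, and let $\C$ be any minor-closed graph class. We prove that $\CSP(\F)$, on instances whose incidence graph lies in $\C$, is either computable in polynomial time or \#P-hard. There are three kinds of $\F$: (1) those tractable on every class; (2) those tractable when $\C$ omits some \emph{fringed grid}, and \#P-hard otherwise; (3) those tractable when $\C$ omits some planar graph, and \#P-hard otherwise. Fringed grids form one explicit sequence of graphs, the same for all $\F$. The second kind consists of the problems that need matchgates in the plane. The algorithm rests on a new structure theorem: a graph with no large fringed grid minor decomposes into pieces that have bounded genus once a bounded set of vertices is identified to a single vertex.
\end{abstract}

\section{Introduction}

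An instance of the counting constraint satisfaction problem $\CSP(\F)$ applies functions from a fixed set $\F$ to tuples of Boolean variables. Its \emph{partition function} is the product of these functions, summed over all assignments. Its \emph{incidence graph} joins each constraint to the variables it involves. The difficulty of the problem depends both on $\F$ and on which incidence graphs are allowed.

On general graphs only affine functions and functions of product type are tractable~\cite{CLX14}. On planar graphs Valiant's holographic algorithms~\cite{Val} solve further problems, by transforming them to Kasteleyn's algorithm for perfect matchings~\cite{Kas}. Cai, Lu and Xia~\cite{CLX10} proved that for real symmetric $\F$ these are the only further problems. Guo and Williams~\cite{GW} extended this to complex weights, and Cai and Fu~\cite{CF} removed the symmetry assumption. Recent dichotomies treat Holant problems on general graphs~\cite{LMW} and planar graph homomorphisms on larger domains~\cite{LM}.

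The basic example of a problem solved by matchgates is the zero-field Ising model of statistical physics, and it remains solvable on some non-planar graphs. These include graphs of bounded genus~\cite{GL,Tes} and graphs with no $K_5$ or no $K_{3,3}$ minor~\cite{LMC}. All these classes are closed under minors. So one may ask for a classification in which both $\F$ and the minor-closed class are arbitrary.

For the single problem of counting perfect matchings, the minor-closed classes have been classified by Thilikos and Wiederrecht~\cite{TW}, building on a hardness result of Curticapean and Xia~\cite{CX}. The obstructions are the \emph{shallow vortex grids}. The closest work to ours is by Meng and Pan~\cite{MP2}, who treat $\CSP(\F)$ on several particular classes and settle all classes defined by excluding a clique. They show that the matchgate problems are tractable on $K_5$-minor-free graphs and \#P-hard on $K_6$-minor-free graphs. If degrees are bounded, the threshold moves to between $K_7$ and $K_8$, as for perfect matchings. Thus a variable of high degree causes hardness that shallow vortex grids do not explain. To our knowledge, the classification of all minor-closed classes was open even for the Ising model.

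We give this classification for every finite $\F$. The \emph{fringed grid} $J_k$ is the $3k\times 3k$ grid, with top row $u_1,\dots,u_{3k}$, together with a new vertex $z$ and the edges
\[
u_{3l-2}u_{3l}\quad\text{and}\quad zu_{3l-1}\qquad(1\le l\le k).
\]
Each edge at $z$ passes under a short arch. The graph $J_k$ is planar after deleting $z$, and it is also a minor of a shallow vortex grid.

In Section~\ref{sec:hard} we prove that every matchgate problem which is not affine is \#P-hard already on the minors of fringed grids. On this class perfect matchings can be counted in polynomial time.

Our second result (Section~\ref{sec:structure}) describes the graphs with no $J_k$ minor. The theorem of~\cite{TW} cuts such a graph into pieces that have bounded genus after a few vertices are \emph{deleted}. This is not enough for \#CSP, since fixing the value of a variable leaves an external field on its neighbours. We show that the pieces can be chosen to have bounded genus after a few vertices are \emph{identified}. Fixed variables can be merged at no cost, so this is the form an algorithm needs.

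Our main theorem (Section~\ref{sec:main}) combines the two. For a minor-closed class $\C$, the problem $\CSP(\F)$ on $\C$ is tractable if it is tractable on all graphs, or if $\C$ omits a planar graph, or if $\F$ is realizable by matchgates under the Hadamard basis, in every order of the variables, and $\C$ omits some $J_k$. In every other case it is \#P-hard. Taking $\C$ to be the planar graphs and $\F$ symmetric gives the \#CSP theorems of~\cite{CLX10,GW}. Taking $\C$ to be the $K_h$-minor-free graphs gives the classification of~\cite{MP2} for unbounded degree. The theorem of Cai and Fu is an ingredient of our proof, and we do not reprove it. Among the new tractable classes are the $K_{3,t}$-minor-free graphs, for every $t$.

\section{Preliminaries}

\subsection{Problems and Definitions}

The set $\F$ is finite and its functions take algebraic complex values, so all computation is in a fixed number field. We write $\CSP_\C(\F)$ for $\CSP(\F)$ restricted to instances with incidence graph in $\C$. Loops and parallel edges are ignored when testing membership in $\C$. \emph{Tractable} means computable in polynomial time.

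We mostly write the values $0,1$ as \emph{spins} $+1,-1$. An \emph{Ising instance} is a graph with an \emph{edge function} $\alpha_e+\beta_e s_us_v$ on each edge $e=uv$. Its partition function is $Z=\sum_s\prod_e(\alpha_e+\beta_es_us_v)$. We write $\psi_w$ for the edge function with value $1$ on equal spins and $w$ on different spins.

Components of a graph are regarded as vertex sets, and $N(C)$ is the set of neighbours of $C$ outside $C$. For $B\subseteq V(G)$, the \emph{torso} $\torso GB$ is $G[B]$ with $N(C)$ made a clique for each component $C$ of $G-B$. We write $G/A$ for the graph obtained by identifying all of $A$ to one vertex $\star$. The set $A$ need not be connected.

\begin{definition}
Let $H$ be drawn in a closed disc, with distinct vertices $a_1,b_1,c_1,\dots,a_m,b_m,c_m$ on the boundary in this order. Identify $a_l$ with $c_l$ for each $l$, and identify all the $b_l$ to one vertex. A graph obtained in this way is called \emph{fringed}.
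\end{definition}

\begin{lemma}\label{lem:fringed}
Every fringed graph is a minor of some $J_k$.
\end{lemma}
\begin{proof}
Redraw $H$ in a rectangle with the listed vertices on the top side. Superimposing a fine grid gives a minor model of $H$ in a grid, in which the branch sets of the listed vertices meet the top row in order. By adding rows above and routing disjoint paths through them, we may assume that the $j$-th of these branch sets contains $u_j$. Now contract the edges $u_{3l-2}u_{3l}$ and $zu_{3l-1}$ for $l\le m$.
\end{proof}

\subsection{Gadgets and Matchgates}

A \emph{planar gadget} is an instance with two distinguished variables, the terminals, whose incidence graph stays planar when the terminals are joined by an edge. It \emph{realizes} the function of the terminals obtained by summing out the other variables. Known nonzero constant factors are ignored.

A \emph{matchgate} is a weighted plane graph with an ordered list of external vertices around its outer face. Its \emph{signature} maps a set $S$ of external vertices to the weighted number of perfect matchings after $S$ is deleted. We use two facts from~\cite{CG}. Matchgate signatures are closed under negating a variable. If $g$ is a matchgate signature with $g(\emptyset)=1$, then $g(S)$ is the Pfaffian of the skew-symmetric matrix with entries $g(\{j,l\})$ for $j<l$ in $S$; in particular it is $0$ for odd $|S|$.

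Write $\chi_S=\prod_{j\in S}s_j$ and $f=\sum_S\hat f(S)\chi_S$. Up to a constant, $\hat f$ is the holographic transform of $f$ under the basis $\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$. Let $\widehat{\mathcal M}$ be the set of $f$ for which $\hat f$ is a matchgate signature. An incidence graph does not record the order of the variables in a constraint. Following~\cite{MP1}, we therefore let $\MP$ be the set of $f$ that lie in $\widehat{\mathcal M}$ under every ordering of their variables. For symmetric $f$ the two conditions coincide.

\subsection{Some Known Results on Counting}

A function of $x\in\{0,1\}^n$ is \emph{affine} if it is a constant times the indicator of an affine subspace over $\mathbb Z_2$ times $i^{Q(x)}$, where $Q$ is an integer quadratic polynomial with even cross terms. It is of \emph{product type} if it is a product of unary functions, binary equalities and binary disequalities. These classes are denoted by $\A$ and $\Pro$. The class $\A$ is closed under products and under summing out a variable~\cite{CLX14}.

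\begin{theorem}[\cite{CLX14}]\label{thm:CLX}
$\CSP(\F)$ is tractable if $\F\subseteq\A$ or $\F\subseteq\Pro$, and is \#P-hard otherwise.
\end{theorem}

\begin{theorem}[\cite{CF}]\label{thm:CF}
Suppose $\F$ is contained in none of $\A$, $\Pro$ and $\widehat{\mathcal M}$. Then $\CSP(\F)$ is \#P-hard on instances drawn in the plane with the variables of each constraint in their cyclic order.
\end{theorem}

The next theorem combines Fisher's reduction to perfect matchings~\cite{Fis} with the Pfaffian formulas of~\cite{GL,Tes}.

\begin{theorem}\label{thm:genus}
For fixed $g$ and a fixed number field, the partition function of Ising instances of Euler genus at most $g$ is computable in polynomial time. The edge functions are part of the input.
\end{theorem}

\subsection{Some Known Results on Minors and Surfaces}\label{sec:known}

The \emph{shallow vortex grid} $\mathcal S_n$ is the cylindrical grid with $n$ cyclic rows of length $4n$, with the extra edges $(1,p+1)(1,p+3)$ and $(1,p+2)(1,p+4)$ in the first row for $p=0,4,\dots,4n-4$.

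\begin{theorem}[\cite{TW}]\label{thm:TW}
For every $n$ there are $\kappa\ge1$ and a polynomial-time algorithm that, given a graph with no $\mathcal S_n$ minor, finds a tree decomposition with the following properties. Adjacent bags share at most $\kappa$ vertices. Each bag, with these shared sets made cliques, has Euler genus at most $\kappa$ after deleting at most $\kappa$ vertices.
\end{theorem}

\begin{lemma}\label{lem:vortex}
$J_k$ is a minor of $\mathcal S_{3k+2}$.
\end{lemma}
\begin{proof}
Use rows $3,\dots,3k+2$ for the grid. For $p=0,8,\dots,8k-8$ take the two disjoint paths
\begin{gather*}
(1,p+1),(1,p+3),(2,p+3),(2,p+4),(2,p+5),(2,p+6),(1,p+6),(1,p+8);\\
(3,p+2),(2,p+2),(1,p+2),(1,p+4),(1,p+5),(1,p+7),(2,p+7),(3,p+7).
\end{gather*}
The paths of the first kind join up to a single path, which is adjacent to each $(3,p+4)$. Contract it to $z$. The paths of the second kind give the arches. Finally contract the unused columns.
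\end{proof}

\begin{theorem}[Two paths theorem~\cite{Sey}]\label{thm:two}
Let $a,b,c,d$ be distinct vertices of $G$, with no two disjoint paths from $a$ to $c$ and from $b$ to $d$. Then there is a set $B\supseteq\{a,b,c,d\}$ such that each component of $G-B$ has at most three neighbours, and $\torso GB$ can be drawn in a disc with $a,b,c,d$ on the boundary in this order. The hypothesis can be tested, and $B$ found, in polynomial time.
\end{theorem}

An \emph{$I$--$\Omega$ separator} is a vertex set meeting every path from $I$ to $\Omega$. It may contain vertices of $I\cup\Omega$.

\begin{lemma}[\cite{Marx,CLL}]\label{lem:important}
For vertex sets $I,\Omega$ and an integer $p$ there is a set of at most $p4^p$ vertices that meets every path from $Q$ to $\Omega$, for every inclusion-minimal $I$--$\Omega$ separator $Q$ with $|Q|\le p$.
\end{lemma}

This set is the union of the at most $4^p$ \emph{important} separators of size at most $p$. Each $Q$ in the lemma is separated from $\Omega$ by one of them.

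We use the following facts about surfaces; see~\cite{MT}. Euler genus does not increase under taking minors, or under replacing a vertex of degree at most three by a clique on its neighbours. Identifying two vertices increases it by at most $2$. A simple graph on $v$ vertices with Euler genus at most $g$ has at most $3(v+g)$ edges, and has no $K_{3,2g+3}$ minor. For fixed $g$, embeddings can be found in polynomial time~\cite{Moh}.

An embedding of a $3$-connected graph is \emph{polyhedral} if the surface is the sphere, or if every non-contractible closed curve meets the graph at least three times. In that case each face is bounded by a cycle, and two faces meet in at most one vertex or one edge. Moreover the faces at a vertex $r$ form a disc, whose boundary cycle passes through all neighbours of $r$. We call this cycle the \emph{rim} of $r$.

A \emph{haven of order $\theta$} in a graph $T$ assigns to each vertex set $X$ with $|X|<\theta$ a component $\beta(X)$ of $T-X$, in such a way that $\beta(Y)\subseteq\beta(X)$ whenever $X\subseteq Y$.

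\begin{lemma}\label{lem:discs}
For all $g,h$ there is $\theta_0(g,h)\ge h$ with the following property. Let $T$ be embedded in a surface of Euler genus at most $g$ and have a haven $\beta$ of order $\theta_0(g,h)$. Then there are four disjoint closed discs, each bounded by a cycle of $T$, and the interior of each contains:
\begin{enumerate}
\item a minor model of the $h\times h$ grid, with vertex set $U$, and a set $\Omega$ consisting of one vertex from each branch set of its top row;
\item $h$ disjoint cycles, the \emph{rings}, each having $U$ strictly inside it;
\item $h$ disjoint paths, the \emph{spokes}, each starting in $\Omega$, otherwise avoiding $U$, and meeting every ring.
\end{enumerate}
Moreover, if $|X|<h$ then every ring that avoids $X$ lies in $\beta(X)$.
\end{lemma}
\begin{proof}
A haven of order $\theta$ defines a tangle of order $\lfloor\theta/3\rfloor$. By the grid theorem for tangles~\cite{RST}, for large $\theta_0$ there is an arbitrarily large wall such that, for $|X|<h$, all its rows that avoid $X$ lie in $\beta(X)$. By~\cite{GRS}, applied to the grid obtained by contracting the wall, a large subwall is drawn in a disc bounded by its perimeter. Take four disjoint large subwalls of it. In each, $h$ central rows and columns give the grid model. The concentric layers around them are the rings, and the upward continuations of the $h$ columns are the spokes. A ring meets at least $h$ rows of the wall, and one of these avoids $X$.
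\end{proof}

\subsection{Characterization of the Functions in $\MP$}

The following is the characterization of Meng and Pan~\cite{MP1}, written in terms of spins. We include a short proof.

\begin{lemma}\label{lem:forms}
Let $f\in\MP$ and $\hat f(V)\ne0$, and put $f_0=f\chi_V/\hat f(V)$. Then $f_0$ takes one of two forms.
\begin{itemize}
\item Form 1: $f_0=\frac12\sum_{s_0=\pm1}\prod_j(1+y_js_0s_j)$, where at least three $y_j$ are nonzero.
\item Form 2: $f_0=1+\sum_{j\ne a}y_js_as_j$ for some index $a$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $f_0\in\MP$ and $\hat f_0(\emptyset)=1$. Put $m_{jl}=\hat f_0(\{j,l\})$. For distinct $a,b,c,d$, the Pfaffian formula writes $\hat f_0(\{a,b,c,d\})$ as the sum of $m_{ab}m_{cd}$, $m_{ac}m_{bd}$ and $m_{ad}m_{bc}$ with one sign reversed. Reordering the variables puts the minus sign on any of the three products. Hence they are equal.

Suppose the graph of nonzero $m_{jl}$ has a triangle, say on $1,2,3$. Choose $y_1^2=m_{12}m_{13}/m_{23}$ and $y_j=m_{1j}/y_1$ for $j>1$. Then $m_{23}=y_2y_3$. The identity $m_{2j}m_{13}=m_{1j}m_{23}$ gives $m_{2j}=y_2y_j$ for $j>3$. Next, $m_{jl}m_{12}=m_{1j}m_{2l}$ gives $m_{jl}=y_jy_l$ for $2<j<l$. So the Pfaffian on an even set $S$ is $\prod_{j\in S}y_j$, which is Form 1.

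Otherwise the graph has no two disjoint edges, since they would span a $K_4$. Its edges then form a star, all larger Pfaffians vanish, and we have Form 2.
\end{proof}

\section{Polynomial Interpolation}

In this section we show that any $f\in\MP\setminus\A$ can simulate all edge functions. Let $\mu=\{\pm1,\pm i\}$.

\begin{lemma}\label{lem:gadget}
If $f\in\MP\setminus\A$, then a planar gadget over $\{f\}$ realizes $1+yst$ for some $y\notin\mu\cup\{0\}$.
\end{lemma}
\begin{proof}
Choose $V$ inclusion-minimal with $\hat f(V)\ne0$. Summing $f$ over the variables outside $V$ gives a nonzero multiple of $\chi_V$. So two copies of $f$ sharing the variables in $V$ realize the function $f_0$ of Lemma~\ref{lem:forms}. Any two-terminal instance with only two constraints is a planar gadget, because $K_{2,n}$ stays planar when two vertices on the side of size $n$ are joined. We may therefore identify and sum out variables of $f_0$ freely.

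Keeping two variables gives $1+m_{jl}s_js_l$, so assume all $m_{jl}\in\mu\cup\{0\}$. Keeping three variables gives $1+ps_1s_2+qs_1s_3+rs_2s_3$. Identifying $s_2$ with $s_3$ then gives
\[
y=\frac{p+q}{1+r},
\]
provided $r\ne-1$. Any of the three coefficients can play the role of $r$. It suffices to arrange $|y|\notin\{0,1\}$. We use that $f_0\notin\A$, whereas $1+wst\in\A$ for $w\in\mu\cup\{0\}$.

In Form 1, some nonzero $y_j$ is outside $\mu$. Take it with two other nonzero $y_l$. Then $p,q,r\in\mu$ and $y_j^2=\pm i$, so $pqr=\pm i$. If two coefficients are equal, call them $p,q$; then $r=\pm i$ and $|y|=\sqrt2$. Otherwise the coefficients are $1$, $-1$ and $\pm i$, and taking $r=1$ gives $|y|=1/\sqrt2$.

In Form 2, at least two $y_j$ are nonzero, so we obtain coefficients $u,v,0$ with $u,v\in\mu$. If $u+v\ne0$, taking $r=0$ gives $|y|\in\{\sqrt2,2\}$. Otherwise we may assume $u\ne-1$, and taking $r=u$ gives $|y|\in\{1/2,1/\sqrt2\}$.
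\end{proof}

\begin{lemma}\label{lem:interp}
Let $f\in\MP\setminus\A$ and let $W$ be a finite set of algebraic edge functions. Computing $Z$ for Ising instances over $W$ on fringed graphs reduces in polynomial time to $\CSP(f)$ on fringed incidence graphs.
\end{lemma}
\begin{proof}
The function from Lemma~\ref{lem:gadget} is a multiple of $\psi_x$ with $x=(1-y)/(1+y)\ne0$. If $|x|=|y|=1$ then $y=\pm i$, which is excluded. Connecting $j$ copies in series realizes $1+y^jst$, and connecting them in parallel realizes $\psi_{x^j}$. So one of these two sequences consists of pairwise non-proportional edge functions.

Suppose $d$ edges carry a given function of $W$. If we put $\alpha+\beta st$ on them, $Z$ becomes a homogeneous polynomial of degree $d$ in $(\alpha,\beta)$. It is determined by its values at $d+1$ members of our sequence. Doing this for each function of $W$ takes polynomially many queries. Replacing edges of the graph in the disc by planar gadgets gives another graph in the disc, so every query has a fringed incidence graph.
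\end{proof}

\section{Hardness on Fringed Grids}\label{sec:hard}

\begin{theorem}\label{thm:hard}
Let $f\in\MP\setminus\A$, and let $\C$ be a minor-closed class containing every $J_k$. Then $\CSP_\C(f)$ is \#P-hard.
\end{theorem}

We first prove two lemmas. The first uses an idea of Curticapean and Xia~\cite{CX}: a crossing can be dragged to the boundary through sign-crossing gadgets~\cite{CG}, since the signs cancel in pairs. The second is the familiar construction of a swap from three controlled gates.

Consider $n$ horizontal \emph{tracks}, numbered from the top, each carrying one spin. A \emph{gate} on tracks $j,j+1$ is a matrix indexed by input spins $(s,t)$ and output spins $(s',t')$. Let $P_j$ be the gate that swaps the two spins, and let $X_j$ be the gate with entries $\frac14(1+st'+ts'-sts't')$.

\begin{lemma}\label{lem:sign}
The gate $2X_j$ is the Ising $4$-cycle $\psi_i(s,s')\,\psi_i(t,t')\,\psi_{-i}(s,t)\,\psi_{-i}(s',t')$. Moreover $P_{j+1}=X_jX_{j+1}P_jX_{j+1}X_j$.
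\end{lemma}
\begin{proof}
Both $2X_j$ and the $4$-cycle equal $-1$ when $s\ne t'$ and $t\ne s'$, and equal $1$ otherwise. For the second statement, use the basis of monomials $s^xt^y$ with $x,y\in\{0,1\}$. The gate $P_j$ exchanges $x$ and $y$. The gate $X_j$ does the same and multiplies by $(-1)^{xy}$. The fivefold product maps the exponents $(w,x,y)$ on three consecutive tracks to $(w,y,x)$, with sign $(-1)^{2wx+2wy}=1$.
\end{proof}

\begin{lemma}\label{lem:swap}
Let $z$ be a spin fixed to $+1$. Then $8P_1$ is realized by a planar ladder of edges $\psi_{-i}$ on tracks $1$ and $2$, together with edges $\psi_i$ from its vertices to $z$.
\end{lemma}
\begin{proof}
Write spins as bits. Take $x_0,\dots,x_3$ on track $1$ and $y_0,\dots,y_3$ on track $2$. Then
\[
\sum_{x_1,x_2,y_1,y_2}(-1)^{\sum_{l=0}^2(x_ly_l+x_lx_{l+1}+y_ly_{l+1})}=8\,[x_3=y_0]\,[y_3=x_0].
\]
Indeed, summing over $x_1$ and $y_2$ forces $y_1=x_0+x_2$ and $y_3=x_0$ modulo $2$, and the remaining exponent is $x_2(y_0+x_3)$. Finally, each factor $(-1)^{xy}$ equals $\psi_{-i}(x,y)\psi_i(x,z)\psi_i(y,z)$.
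\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Theorem~\ref{thm:CLX}, $\CSP(\psi_2)$ is \#P-hard. Given an instance with $n$ variables, put them on $n$ tracks. For each constraint, bring its two variables to adjacent tracks by swaps and apply the diagonal gate $\psi_2$. The partition function is the sum of all entries of the product of these gates.

By Lemma~\ref{lem:sign}, each $P_j$ is a product of $4(j-1)$ gates of type $X$ and one gate $P_1$. Substitute the $4$-cycles and the ladders, using the same vertex $z$ for all ladders. This gives an Ising instance of polynomial size. Flipping all spins preserves weights, so leaving $z$ free only doubles $Z$. Thus $Z$ is a known nonzero multiple of the answer.

Without $z$, the instance is drawn in a rectangle with track $1$ along the top side. All neighbours of $z$ lie on tracks $1$ and $2$. Stretch each spin along its track into a path of edges $\psi_0$, which enforce equality. Each edge to $z$ can then be drawn through the strip between the first two tracks, leaving the rectangle across its own $\psi_0$-edge $a_lc_l$ of track $1$. We take these edges $a_lc_l$ pairwise disjoint. Delete each $a_lc_l$, and end the edge that crossed it at a new boundary vertex $b_l$. Identifying $a_l$ with $c_l$, and all the $b_l$ to $z$, gives a fringed instance with the same $Z$. Its edge functions are $\psi_0,\psi_2,\psi_{\pm i}$. Lemmas~\ref{lem:interp} and~\ref{lem:fringed} complete the proof.
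\end{proof}

\section{Structure of Graphs without a Fringed Grid}\label{sec:structure}

The algorithmic half of the dichotomy depends on the following theorem.

\begin{theorem}\label{thm:structure}
For every $k$ there are integers $\sigma,\gamma$ and a polynomial-time algorithm with the following property. Given a graph $G$ with no $J_k$ minor and a set $S$ of at most $\sigma$ vertices, it finds sets $S\subseteq A^*\subseteq B^*\subseteq V(G)$ with $|A^*|\le\gamma$ such that
\begin{enumerate}
\item $\torso G{B^*}/A^*$ has Euler genus at most $\gamma$;
\item each component of $G-B^*$ has fewer than $\sigma$ neighbours in $G$, and at most three neighbours in $G/A^*$.
\end{enumerate}
\end{theorem}

Applied recursively to the components, the theorem gives a tree decomposition in which every torso has bounded genus after a bounded set is identified.

The proof starts from a piece given by Theorem~\ref{thm:TW} and shows that the neighbours of the deleted vertices are essentially covered by a bounded number of faces. Face covers have been obtained from excluded rooted $K_{2,t}$ minors in~\cite{FKSY}, and marked vertices are confined to vortices in~\cite{GPW}. That apex vertices seeing few faces are harmless for counting was observed for matchings in~\cite{Cur16}. The use of $S$ to drive a recursion follows~\cite{RS13}, and our greedy selection is in the spirit of~\cite{FPST}.

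Let $\kappa$ be the constant of Theorem~\ref{thm:TW} for $n=3k+2$. By Lemma~\ref{lem:vortex} that theorem applies to $G$. Put
\begin{gather*}
q=4\kappa k,\qquad M=49(9q^3+\kappa),\qquad \xi=6M+(2\kappa+2)M^3+M(3M+2)4^{3M+2},\\
h=\xi+3q+3,\qquad \theta=\theta_0(\kappa,h)+4\kappa+4\xi+6,\qquad \sigma=2\theta .
\end{gather*}

We first dispose of two easy cases. If $|V(G)|\le\sigma$, take $A^*=B^*=V(G)$. Otherwise enlarge $S$ so that $|S|=\sigma$. Call a vertex set \emph{heavy} if it contains more than $\theta$ vertices of $S$, and \emph{light} otherwise. If all components of $G-X$ are light for some $X$ with $|X|<\theta$, take $A^*=B^*=S\cup X$. A component of $G-B^*$ then has at most $|X|+\theta<\sigma$ neighbours. So from now on $G-X$ has a heavy component, necessarily unique, whenever $|X|<\theta$.

Suppose $A\subseteq B$, $|A|\le4\kappa$, and all components of $G-B$ are light. Let $T=\torso GB-A$. For $X\subseteq V(T)$, the components of $T-X$ are the traces on $B$ of the components of $G-A-X$ that meet $B$. When $|X|<\theta-4\kappa$ the heavy component meets $B$. Its trace $\beta(X)$ defines a haven in $T$, and we call it the \emph{main} component of $T-X$. For a component $C$ of $G-B$ we write $\tau(C)=N(C)\setminus A$. This set is a clique of $T$.

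\begin{lemma}\label{lem:frame}
In polynomial time we can find such $A$ and $B$ for which $T$ is $4$-connected and has a polyhedral embedding in a surface $\Sigma$ of Euler genus at most $\kappa$, every triangle of $T$ bounds a face, and $|\tau(C)|\le3$ for every $C$.
\end{lemma}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:TW}. Direct each tree edge towards the side containing the heavy component left by deleting the vertices its two bags share. Let $B$ be the bag of a sink. Then all components of $G-B$ are light, and there is $A\subseteq B$ with $|A|\le\kappa$ such that $T$ has Euler genus at most $\kappa$. Now apply two operations as long as possible, giving priority to the first.
\begin{enumerate}
\item If $|X|\le3$ and $K$ is a component of $T-X$ other than the main one, remove $K$ from $B$.
\item If $|X|\le3$ and $T-X$ has smaller Euler genus than $T$, add $X$ to $A$.
\end{enumerate}
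The first operation creates one new component of $G-B$, which is light. It replaces $K$ in $T$ by a clique on at most three vertices, so the genus does not increase. The second is used at most $\kappa$ times, so $|A|\le4\kappa$.

At the end $T$ is $4$-connected; it has at least six vertices because of the haven. Take an embedding of minimum Euler genus. If a non-contractible simple closed curve met $T$ only in a set $X$ of at most three vertices, cutting along it would embed the connected graph $T-X$ in a surface of smaller Euler genus. So the embedding is polyhedral and every triangle bounds a disc. By $4$-connectivity, all other vertices lie on one side of the triangle. If they lie in the disc, then $T$ is planar and the other side is also a disc. Either way the triangle bounds a face. A $K_4$ in $T$ would now force a vertex of degree three, so $|\tau(C)|\le3$.
\end{proof}

Fix these $A,B,T,\Sigma$. Call a vertex of $G-A$ \emph{red} if it has a neighbour in $A$. Call a component of $G-B$ red if it contains a red vertex. We next list the places where $A$ is attached to $T$.

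\begin{definition}
A \emph{vertex site} is a vertex $r$ of $T$ that is red, or that lies in $\tau(C)$ for a red component $C$ with $|\tau(C)|\le2$. Its \emph{core} is $\{r\}$, its \emph{ports} are the neighbours of $r$ in $T$, and its \emph{faces} are the faces at $r$. We call $r$ its \emph{hub}.

A \emph{triangle site} is a red component $C$ with $\tau(C)=\{a,b,c\}$ of size three. Its core and its set of ports are both $\tau(C)$. The side $ac$ is \emph{thick} if $G-A$ contains two disjoint paths, one from $a$ to $c$ with no inner vertex in $B$, and one from $b$ through $C$ to a red vertex of $C$. Otherwise the side is \emph{thin}. The faces of the site are the face bounded by $\tau(C)$ and the other face on each thin side.

For a site $o$, let $D(o)$ be the set of vertices on its faces.
\end{definition}

Every face of a site contains a vertex of its core. Since $C$ is connected, a thin side $ac$ is not an edge of $G$, and no component other than $C$ is adjacent to both $a$ and $c$.

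A set $X\subseteq V(T)$ \emph{shields} a vertex if, for some $Y$ with $|Y|\le2$, that vertex lies in a component of $T-(X\cup Y)$ other than the main one. It \emph{settles} a site $o$ if it meets $D(o)$ or shields a vertex of the core of $o$. By the monotonicity of $\beta$, a superset of $X$ of size at most $4\xi$ settles every site that $X$ settles.

\begin{lemma}\label{lem:key}
Some set of at most $4\xi$ vertices of $T$ settles every site.
\end{lemma}
\begin{proof}
Take the four discs of Lemma~\ref{lem:discs}. Each core misses at least one of them. So it suffices to fix one disc $\Delta$, with its $U$, $\Omega$, rings and spokes, and to settle all sites whose cores miss $\Delta$ using at most $\xi$ vertices. Suppose this is impossible. We will find a $J_k$ minor in $G$. For the sites in question, $D(o)$ avoids the interior of $\Delta$. Put $T'=T-(U\setminus\Omega)$.

We choose sites $o_1,\dots,o_M$ and sets $\emptyset=X_0\subseteq X_1\subseteq\cdots$, where $o_{j+1}$ is any site with core missing $\Delta$ that $X_j$ does not settle. Write $D_l=D(o_l)$. We maintain a set $I_j$, consisting of three ports of each of $o_1,\dots,o_j$, that is joined to $\Omega$ by $3j$ disjoint paths of $T'$. The set $X_j$ is the union of
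\begin{itemize}
\item $X_{j-1}$, $I_j$ and the core of $o_j$;
\item all vertices lying in three of $D_1,\dots,D_j$;
\item the set given by Lemma~\ref{lem:important} for $I_j,\Omega$ in $T'$, with $p=3j+2$.
\end{itemize}

Let the \emph{region} of a site be the union of its open faces with its hub and the edges at the hub, or with its thin sides. Ends of edges other than the hub are not included. A region is a connected open set. The faces of $o_l$ all meet $X_l$, so no later site has any of them as a face. Hence the regions are disjoint, and the hub of $o_l$ lies in no $D_j$ with $j\ne l$. If three sets $D_l$ share $t$ vertices, their regions yield a $K_{3,t}$ minor drawn in $\Sigma$, so $t\le2\kappa+2$. It follows that $|X_j|\le\xi$, and an unsettled site $o_{j+1}$ exists. Note also that no vertex lies in four of the sets $D_l$.

\begin{myclaim}
The set $I_j$ can be extended by three ports of $o_{j+1}$.
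\end{myclaim}

Let $P$ be the set of ports of $o_{j+1}$. It is disjoint from $X_j\supseteq I_j$. The vertex sets that can be joined to $\Omega$ by disjoint paths form a matroid. So if the claim fails, Menger's theorem gives an $(I_j\cup P)$--$\Omega$ separator $Q$ in $T'$ with $|Q|\le3j+2$. It contains a minimal $I_j$--$\Omega$ separator $Q'$, and $|Q'|\ge3j$. Put $Y=Q\setminus Q'$. Then $|Y|\le2$, and $X'=X_j\cup Y$ meets every $P$--$\Omega$ path of $T'$.

Since $|X'|<h$, some ring and some spoke avoid $X'$, and that ring lies in $\beta(X')$. Suppose a port lay in $\beta(X')$. We could walk from it in $T-X'$ until we first reach this ring, which happens before we reach $U$, and then follow the ring and the spoke to $\Omega$. This is impossible. So no port lies in $\beta(X')$.

For a triangle site, some vertex of the core is outside $X'$, and it is shielded. For a vertex site, the hub $r$ has no neighbour in $\beta(X')$. Then $\beta(X')$ is also the main component of $T-(X'\setminus\{r\})$, and it does not contain $r$. So $r$ is shielded. In both cases $X_j$ settles $o_{j+1}$, a contradiction. This proves the claim.

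\medskip
We now have $3M$ disjoint paths, three for each site, which we call its \emph{legs}. We may assume that each leg meets $U$ only in its last vertex, its \emph{foot}. If a leg passes through the hub of its own site, we start it at the next vertex, which is again a port.

\begin{myclaim}
There are $9q^3+\kappa$ sites for which the sets $D_l\cup(\text{legs of }o_l)$ are pairwise disjoint.
\end{myclaim}

Say that two sites conflict if these sets meet. First count the pairs with $D_j\cap D_l\ne\emptyset$. Place a point in each region and join it, within the region, to the vertices that $D_l$ shares with other sets. Each shared vertex gets degree two or three, and we replace it by a clique. This draws all such pairs as edges in $\Sigma$, so there are at most $3(M+\kappa)$ of them.

Next delete all hubs from the legs. This leaves at most $4M$ subpaths. They avoid all regions, because a thin side joins the first vertices of two different legs. If $D_l$ meets a leg then it meets one of its subpaths. Contracting the subpaths, we draw in $\Sigma$ a bipartite graph on at most $5M$ vertices that records these incidences. It has at most $3(5M+\kappa)$ edges. In total at most $24M$ pairs conflict, and Tur\'an's theorem gives $M/49$ sites without conflicts. This proves the claim.

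\medskip
Keep only these sites. For each, name its legs $L_a,L_b,L_c$ in the left-to-right order of their feet, and let $a,b,c$ be their first vertices. The \emph{short link} of the site is the path $arc$ through the hub, or the edge $ac$ for a triangle site. Its \emph{arch} $\Lambda$ is the following path of $T$ from $a$ to $c$:
\begin{itemize}
\item for a vertex site, the arc of the rim that avoids $b$;
\item for a triangle site with $ac$ thin, the rest of the boundary of the other face on $ac$;
\item for a triangle site with $ac$ thick, the edge $ac$.
\end{itemize}
The arch lies in $D(o)$ and avoids both $b$ and the hub.

\begin{myclaim}
For at most $\kappa$ of the sites does $\Lambda$ meet $L_b$.
\end{myclaim}

Suppose they meet in a vertex $v$. Then the site is of one of the first two types. Draw a curve from $b$ to $v$ inside the region, crossing the short link exactly once, and close it along $L_b$. This closed curve avoids $U$. Form a cycle from the short link, $L_a$, $L_c$ and a path in $T[U]$. The curve of a site crosses the cycle of the same site once, and is disjoint from the cycles of all other sites. So the curves are linearly independent in $H_1(\Sigma;\mathbb Z_2)$, which has dimension at most $\kappa$. This proves the claim, and we discard those sites.

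\medskip
An \emph{open fringe} is a graph of the following kind. Take a grid with $h$ rows and vertices $a_1,b_1,c_1,\dots,a_q,b_q,c_q$ in this order on its top row. For each $l$ add a vertex $p_l$ adjacent to $a_l$ and $c_l$, and a vertex $r_l$ adjacent to $b_l$. An open fringe has no triangle. We find a model of one in $T$, with branch sets $P_l$ for $p_l$ and $R_l$ for $r_l$.

Each of the at least $9q^3$ remaining sites defines an interval of columns, from the foot of $L_a$ to the foot of $L_c$. Either $q$ of these intervals are disjoint, or $9q^2$ of them have a common point.

(1) Suppose $q$ intervals are disjoint. For the $l$-th, let $P_l$ be $L_a\cup\Lambda\cup L_c$ without the feet. Let $R_l$ be $L_b$ without its foot, together with the hub if there is one.

(2) Otherwise we have $9q^2$ sites whose left feet all precede all their right feet. By the Erd\H os--Szekeres theorem, $3q$ of them have monotone right feet when sorted by left feet. Use as the grid only the columns up to the last of their left feet, and group the sites into $q$ consecutive triples. For the $l$-th triple, let $P_l$ consist of $L_a$, $L_c$ and the short link of the first and third sites, without the left feet, together with the top-row branch sets from one of their right feet to the other. By monotonicity these stretches of the top row are disjoint for different $l$. Let $R_l$ be the leg $L_a$ of the middle site without its foot, together with its hub if there is one.

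In both cases $R_l$ meets the core of a site, which we call the site of $R_l$.

\begin{myclaim}
The open fringe has a model in $G-A$ in which the branch set of every $r_l$ contains a red vertex.
\end{myclaim}

In the model in $T$, choose a spanning tree of each branch set and one edge for each required adjacency. For the $P_l$, $R_l$ and their adjacencies, choose only edges of the legs, arches and links named above, the edges joining a hub to its leg, and edges of the grid model. Call the chosen edges \emph{used}. They contain no triangle, since the open fringe has none. So for each component $C$ of $G-B$, the used edges inside $\tau(C)$ have a common end. If there are such edges, add $C$ to the branch set of a common end. This replaces every used edge that is missing from $G$.

For the site of each $R_l$ we adjust this rule.
\begin{itemize}
\item Suppose it is a vertex site $r$ that is not itself red. Add to $R_l$ a red component $C$ with $r\in\tau(C)$ and $|\tau(C)|\le2$. This agrees with the rule, as $r$ is an end of the only possible edge.
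\item Suppose it is a triangle site $C$, and we are in case (2) or $ac$ is thin. Then no edge inside $\tau(C)$ is used, and we add $C$ to $R_l$.
\item Suppose it is a triangle site $C$ in case (1), with $ac$ thick. Then $ac$ is the only used edge inside $\tau(C)$. Instead of assigning all of $C$, add the two paths witnessing thickness to $P_l$ and $R_l$ respectively. If the first path runs through another component, the rule has already put that component in $P_l$.
\end{itemize}
Different adjustments concern different components, because the sets $D(o)$ are disjoint. This proves the claim.

\medskip
Since $q\ge k|A|$, some $z\in A$ is adjacent to the branch sets of $k$ of the vertices $r_l$. Contract these into $z$, contract the corresponding $p_l$ to arches, and remove the unused rows and columns by deletion and contraction. This gives a $J_k$ minor of $G$, a contradiction.
\end{proof}

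\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Thickness can be tested by Theorem~\ref{thm:two}, and a set $X$ as in Lemma~\ref{lem:key} can be found by exhaustive search. Put $A_1=A\cup X$.

We first remove the shielded vertices. Call $K$ a \emph{pocket} if, for some $Y$ with $|Y|\le2$, it is a component of $T-(X\cup Y)$ other than the main one. Suppose two pockets $K,K'$ intersect or are adjacent, and neither contains the other. Then each contains a neighbour of the other, so $K\cup K'$ has at most two neighbours outside $X$. It avoids $\beta(X\cup N_T(K)\cup N_T(K'))$, so it is again a pocket. Thus the maximal pockets are disjoint and non-adjacent. As $T$ is $4$-connected, each has a neighbour in $X$.

Let $B_1$ be $B$ without the maximal pockets. Each maximal pocket $K$, together with the components of $G-B$ attached to it, forms one light component of $G-B_1$. Its neighbours lie in $A_1$ and in the set $N_T(K)\setminus X$ of size at most two.

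Next we modify the drawing of $T$. For each face $F$ that meets $X$, fix a vertex $x_F\in X$ on it.
\begin{enumerate}
\item Let $r\in B_1\setminus X$ be a vertex site. It is settled but not shielded, so some face $F$ at $r$ meets $X$. Draw an edge $rx_F$ in $F$.
\item Let $C$ be a triangle site with $\tau(C)=\{a,b,c\}\subseteq B_1\setminus X$. For the same reason it has a thin side, say $ac$, whose other face $F$ meets $X$. Subdivide $ac$ by a vertex $z_C$, and draw an edge $z_Cx_F$ in $F$. Let $G_C$ be $G[C\cup\tau(C)]$ with $z_C$ joined to the red vertices of $C$. Since $ac$ is thin, Theorem~\ref{thm:two} applies to $a,b,c,z_C$ in $G_C$ and gives a set $B_C$. Draw $\torso{G_C}{B_C}$ in the face bounded by $a,b,c,z_C$. Then contract the edge $z_Cx_F$. We say that $C$ has been \emph{opened}.
\item Identify $X$ to a vertex $\star$. Contract each maximal pocket to a vertex, and replace that vertex by a clique on its at most three neighbours.
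\end{enumerate}
The first two steps create no crossing. All new edges in a face $F$ end at $x_F$, the opened triangles do not meet $X$, and a thin side belongs to only one component. So the final graph has Euler genus at most $\kappa+2|X|$.

Let $B_2$ be the union of $B_1$ and the sets $B_C\cap C$ for opened $C$. We check that the final graph contains $\torso G{B_2}/A_1$.
\begin{itemize}
\item Edges of $G$ within $B_1\setminus A$ are edges of $T$, and none of them was subdivided. Edges from $A$ to $B_1\setminus A_1$ are supplied by step 1.
\item The edges and cliques arising inside opened components are supplied by step 2. The cliques arising from pockets are supplied by step 3.
\item For any other component $C$ of $G-B$ with $\tau(C)\subseteq B_1$, the clique on $\tau(C)$ is still present. If $C$ is red, then either $\tau(C)$ meets $X$, or $|\tau(C)|\le2$ and its vertices are vertex sites. In both cases the required edges to $\star$ are present.
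\end{itemize}
The same list shows that every component of $G-B_2$ has at most three neighbours in $G/A_1$. It therefore has at most $|A_1|+3<\theta$ neighbours in $G$. All these components are light.

Finally let $B^*=B_2\cup S$. Let $A^*$ consist of $A_1$, $S$, and the neighbours of the components of $G-B_2$ that meet $S$. This adds at most $4\sigma$ vertices to $A_1$, so the genus grows by at most $8\sigma$. A new component of $G-B^*$ lies in an old component $C$ that meets $S$. Its neighbours lie in $N(C)\cup(C\cap S)$, which is a subset of $A^*$ of size less than $2\theta=\sigma$. So the theorem holds with $\gamma=4\kappa+8\xi+8\sigma$.
\end{proof}

\section{Dichotomy for Weighted \#CSP on Minor-Closed Classes}\label{sec:main}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite set of algebraic complex-valued functions of Boolean variables, and let $\C$ be a minor-closed graph class. Then $\CSP_\C(\F)$ is tractable in each of the following cases, and \#P-hard in all others:
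\begin{enumerate}
\item $\F\subseteq\A$ or $\F\subseteq\Pro$;
\item $\C$ omits some planar graph;
\item $\F\subseteq\MP$ and $\C$ omits some fringed grid $J_k$.
\end{enumerate}
\end{theorem}

Two lemmas give the algorithm for the third case. The first turns the instance into an Ising model without changing its graph.

\begin{lemma}\label{lem:toIsing}
If $\F\subseteq\MP$, then the value of an instance with incidence graph $G$ can be computed from polynomially many Ising partition functions on $G$, over a fixed number field.
\end{lemma}
\begin{proof}
We may assume that no constraint is identically zero. Give each constraint vertex a spin $s_0$, and write the constraint as a constant times $\chi_Vf_0$, as in Lemma~\ref{lem:forms}. In Form 1, $f_0$ is already a sum over $s_0$ of a product of edge functions. In Form 2, put $y_a=1$. Then $f_0=s_a\sum_jy_js_j$, and
\[
\tfrac12\sum_{s_0}s_0\prod_j(1+\varepsilon y_js_0s_j)=\varepsilon\sum_jy_js_j+O(\varepsilon^2).
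\]
If $m$ constraints have Form 2, the answer is therefore a known multiple of the coefficient of $\varepsilon^m$ in a polynomial of polynomially bounded degree. We obtain it by interpolation.

Each evaluation has the form $\sum_s\chi_W(s)\prod_e(\alpha_e+\beta_es_us_v)$ for some $W\subseteq V(G)$. If $W$ meets a component of $G$ in an odd number of vertices, flipping that component shows that the sum is zero. Otherwise a spanning forest contains an edge set whose odd-degree vertices are exactly $W$. Then $\chi_W$ is the product of $s_us_v$ over these edges, and it is absorbed into their edge functions.
\end{proof}

The second lemma replaces parts attached at three vertices by small gadgets, as is done for matchings in~\cite{STW,Cur14}. To avoid zeros and square roots we work with power series, as in Strassen's elimination of divisions~\cite{Str}.

\begin{lemma}\label{lem:Ising}
For fixed $k$ and a fixed number field $\mathbb K$, the partition function of Ising instances with no $J_k$ minor is computable in polynomial time. The edge functions are part of the input.
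\end{lemma}
\begin{proof}
Let $C$ be a connected vertex set with $|N(C)|<\sigma$. For an assignment $\rho$ on $N(C)$, let $Z_C(\rho)$ be the sum, over the spins in $C$, of the product over all edges with an end in $C$. Note that $Z_C(-\rho)=Z_C(\rho)$. We compute these tables recursively, starting from the components of $G$.

Choose $v\in C$ and apply Theorem~\ref{thm:structure} to $G[C\cup N(C)]$ with $S=N(C)\cup\{v\}$. The components $C'$ left by deleting $B^*$ are disjoint subsets of $C\setminus\{v\}$. Compute their tables recursively. There are at most $|V(G)|$ calls in all.

Now enumerate the assignments $\rho$ on $A^*$. For each we must sum, over the spins in $B^*\setminus A^*$, a product of edge functions and tables $Z_{C'}$. Substitute $s_a=\rho_as_\star$ for $a\in A^*$ and sum over $s_\star$ as well, which doubles the value. Let $H$ be the torso on $B^*$ with $A^*$ identified. Each factor is now a function on a clique of $H$ of size at most three, and is invariant under flipping all its spins. Factors on at most two spins are constants or edge functions.

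Let $m$ be the number of ternary factors. Such a factor has a value $w_0$ when its spins agree, and a value $w_j$ when the $j$-th spin differs from the other two. Replace each $w_j$ by $w_j(t)=1+t(w_j-1)$. The sum becomes a polynomial $\Phi(t)$ of degree at most $m$, and we want $\Phi(1)$. Let $\ell_j$ be the square root of $w_j(t)$ in $1+t\,\mathbb K[[t]]$. The deformed factor equals
\[
w_0(t)\,\psi_{x_{12}}(s_1,s_2)\,\psi_{x_{13}}(s_1,s_3)\,\psi_{x_{23}}(s_2,s_3),\qquad
x_{12}=\frac{\ell_1\ell_2}{\ell_0\ell_3},\quad x_{13}=\frac{\ell_1\ell_3}{\ell_0\ell_2},\quad x_{23}=\frac{\ell_2\ell_3}{\ell_0\ell_1}.
\]
Truncate the three series after degree $m$. This gives an Ising instance on $H$ whose partition function is a polynomial in $t$ of degree $O(m^2)$, congruent to $\Phi$ modulo $t^{m+1}$. Since $H$ has Euler genus at most $\gamma$, Theorem~\ref{thm:genus} and interpolation give this polynomial, and hence $\Phi(1)$.

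Every table entry is an exact partial partition function of the input. So its bit length is polynomial in the input size, whatever the depth of the recursion. The same then holds for the coefficients of the truncated series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Case 1 is tractable by Theorem~\ref{thm:CLX}. In case 2 the graphs in $\C$ have bounded treewidth~\cite{RST}. The arities are bounded too, so dynamic programming applies. Case 3 is tractable by Lemmas~\ref{lem:toIsing} and~\ref{lem:Ising}.

Suppose none of the three cases holds. If $\F\subseteq\MP$, then $\C$ contains every $J_k$ and $\F$ contains a function outside $\A$. The problem is \#P-hard by Theorem~\ref{thm:hard}.

If $\F\not\subseteq\MP$, let $\F'$ be the closure of $\F$ under permutations of variables. It is contained in none of $\A$, $\Pro$ and $\widehat{\mathcal M}$, so Theorem~\ref{thm:CF} applies to it. A planar instance over $\F'$ is an instance over $\F$ with the same incidence graph, and $\C$ contains all planar graphs. So the problem is \#P-hard.
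\end{proof}

\begin{corollary}
Let $\F\subseteq\MP$ and $\F\not\subseteq\A$. On $H$-minor-free graphs, $\CSP(\F)$ is tractable if $H$ is a minor of some $J_k$, and \#P-hard otherwise. In particular it is tractable if $H=K_{3,t}$ or if $H$ can be drawn with one crossing, and it is \#P-hard if $H=K_{4,4}$ or $H=K_6$.
\end{corollary}
\begin{proof}
The first statement follows from Lemmas~\ref{lem:toIsing} and~\ref{lem:Ising} and Theorem~\ref{thm:hard}. In $J_t$, each $u_{3l-1}$ is adjacent to $z$, to the path $u_1u_3u_4u_6\cdots$, and to the rows below the top row. This gives a $K_{3,t}$ minor. If $H$ is drawn with one crossing, cut out a small disc around the crossing. Call the four loose ends $a_1,b_1,c_1,b_2$ and add isolated vertices $a_2,c_2$. This shows that $H$ is a minor of a fringed graph. Finally, every minor of $J_k$ can be made planar by deleting one vertex, which is false for $K_{4,4}$ and $K_6$.
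\end{proof}

\section*{Appendix: Consequences for the Ising Model}

Consider the zero-field Ising model with the same edge function $\psi_w$ on every edge, where $w\notin\{0,\pm1,\pm i\}$ is algebraic. Here we restrict the interaction graph itself to a minor-closed class $\C$, and allow parallel edges. If $\C$ omits some $J_k$, then Lemma~\ref{lem:Ising} computes the partition function in polynomial time. If $\C$ contains every $J_k$, the problem is \#P-hard. Indeed, the proof of Theorem~\ref{thm:hard} can use series and parallel connections of $\psi_w$ as its gadgets, and these keep the interaction graph fringed.

Interpolating in $w$ also counts the cuts of each size. So a maximum cut size can be computed in polynomial time on every class that omits a fringed grid. We make no claim that the maximum cut problem is hard on the remaining classes.

Fixing the spin of $z$ turns its edges into a magnetic field. A field on the boundary of a planar system is harmless, since adding $z$ keeps the graph planar. Theorem~\ref{thm:hard} says that allowing a field one layer below the boundary already makes the model \#P-hard. Theorem~\ref{thm:structure} says that, among minor-closed classes, there is no other source of hardness.

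\end{document}
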